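\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bA}{\mathbb A}\newcommand{\bG}{\mathbb G}\newcommand{\bL}{\mathbb L}
\newcommand{\bD}{\mathbb D}\newcommand{\bO}{\mathbf O}
\newcommand{\cg}{\check{\mathfrak g}}\newcommand{\cp}{\check{\mathfrak p}}
\newcommand{\cn}{\check{\mathfrak n}}\newcommand{\fk}{\mathfrak k}
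\newcommand{\pp}{\mathsf p}\newcommand{\qq}{\mathsf q}\newcommand{\rr}{\mathsf r}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\spec}{\mathrm{spec}}\newcommand{\Nilp}{\mathrm{Nilp}}
\newcommand{\Bun}{\mathrm{Bun}}\newcommand{\LS}{\mathrm{LS}}\newcommand{\fLS}{\widetilde{\mathrm{LS}}}
\newcommand{\Gr}{\mathrm{Gr}}\newcommand{\IC}{\mathrm{IC}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\Spin}{\mathrm{Spin}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\QCoh}{QCoh}\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Dmod}{D-mod}\DeclareMathOperator{\Poinc}{Poinc}
\DeclareMathOperator{\CT}{CT}\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\colim}{colim}\DeclareMathOperator{\gr}{gr}

\newtheorem{thm}{Theorem}[section]
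\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[Minimal rank periods under geometric Langlands]{The image of minimal rank periods under\\ the geometric Langlands equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be a reductive subgroup of minimal rank in a simple, simply connected group $G$, such as $\Sp_{2n}\subset\SL_{2n}$ or $F_4\subset E_6$. For a curve of genus at least two in characteristic zero, we show that the geometric Langlands equivalence sends the period sheaf of $G/H$ to the $L$-sheaf predicted by Ben-Zvi, Sakellaridis and Venkatesh, up to a cohomological shift. The proof rests on a recognition theorem for automorphic sheaves whose Arthur type is an even nilpotent orbit.
\end{abstract}

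\maketitle

\section{Introduction}
Fix an algebraically closed field $k$ of characteristic zero, a smooth projective connected curve $X$ over $k$ of genus $g\ge2$, and a square root of $\omega_X$. For a reductive group $G$ with dual group $\check G$, the papers \cite{GLC1,GLC2,GLC3,GLC4,GLC5} provide an equivalence
\[
\bL_G\colon\Dmod(\Bun_G)\simeq\IndCoh_\Nilp(\LS_{\check G}).
\]
A reductive subgroup $H\subset G$ gives a morphism $\pi\colon\Bun_H\to\Bun_G$ and a \emph{period sheaf}
\[
\cP_H:=\pi_!\,k_{\Bun_H}.
\]
When $G/H$ is spherical, the global geometric conjecture of relative Langlands duality \cite[\S12]{BZSV} predicts $\bL_G(\cP_H)$. The case $H=G$ is a conjecture of V.~Lafforgue, proved by Suzuki \cite{Suz}. We prove the prediction for the subgroups of minimal rank.

\subsection{The expectation of Ben-Zvi, Sakellaridis and Venkatesh}\label{ss:expect}
A connected reductive subgroup $H$ has \emph{minimal rank} if $G/H$ is spherical of rank $\operatorname{rk}G-\operatorname{rk}H$. By Ressayre's classification \cite{Res}, such a pair with $G$ semisimple is, up to isogeny, a product of group cases $H\subset H\times H$ and of pairs in the following table. There $G$ is simple and simply connected, $e\in\cg$ is the nilpotent element attached to $G/H$, and $\check R\subset\check G$ is the centralizer of an $\mathfrak{sl}_2$-triple containing $e$.
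\begin{equation}\label{eq:table}
\begin{array}{c|c|c|c}
G&H&e&\check R\\\hline
G&G&\text{regular}&1\\
\SL_{2n}\ (n\ge2)&\Sp_{2n}&(2^n)&\PGL_n\\
\Spin_{2n}\ (n\ge4)&\Spin_{2n-1}&(2n-3,1^3)&\PGL_2\\
\Spin_7&G_2&(3,3)&\PGL_2\\
E_6&F_4&D_4&\PGL_3
\end{array}
\end{equation}

Let $h$ be the neutral element of the triple and $\cg=\bigoplus\cg_i$ its grading. In each case $e$ is even, so $h/2$ is a cocharacter of the adjoint group $\check G$. Let $\check N^-$ be the unipotent subgroup with Lie algebra $\cg_{<0}$, and put $\check S=\check R\check N^-$. Pairing with $e$ defines a character $\psi\colon\check S\to\bG_a$. The group $\bG_m$ acts on $\check S$ through $h/2$, and we obtain a correspondence
\[
\begin{tikzcd}
&\LS_{\check S}/\bG_m\arrow[swap]{dl}{\iota}\arrow{dr}{\Sigma}\\
\LS_{\check G}&&\Omega\bA^1/\bG_m.
\end{tikzcd}
\]
Here $\Omega\bA^1=0\times_{\bA^1}0$, and $\Sigma$ is induced by $\psi$ and the trace map $\LS_{\bG_a}\simeq C_\dR(X)[1]\to k[-1]$. The skyscraper sheaf $k$ on $\Omega\bA^1/\bG_m$ has a self-extension $\xi_0\colon k\to k(1)[2]$, and the spectral exponential sheaf of \cite[\S11.6]{BZSV} is $\exp^\spec=\colim_nk(n)[2n]$. The predicted $L$-sheaf is
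\[
\Poinc_e^\spec:=\Gamma_\Nilp\,\iota_*\Sigma^!(\exp^\spec),
\]
where $\Gamma_\Nilp$ is right adjoint to the inclusion of $\IndCoh_\Nilp$ in $\IndCoh$.

\begin{thm}\label{thm:main}
For every pair $(G,H)$ in \eqref{eq:table} there are an integer $d$ and an isomorphism
\[
\bL_G(\cP_H)\simeq\Poinc_e^\spec[d].
\]
\end{thm}

In particular the $H$-period $C_\dR(\Bun_H,\pi^!\cF)$ of an arbitrary D-module $\cF$ is $\Hom(\Poinc_e^\spec[d],\bL_G\cF)$. We do not compute $d$. The hypothesis $g\ge2$ is used only to know that $\LS_{\check R}$ is a classical stack.

\begin{remark}
The theorem implies the corresponding statement for $\Sp_{2n}\subset\GL_{2n}$. By (L3) of \S\ref{ss:compat} and adjunction, $!$-pushforward along $\Bun_{\SL_{2n}}\to\Bun_{\GL_{2n}}$ corresponds to pullback along $\LS_{\GL_{2n}}\to\LS_{\PGL_{2n}}$. By base change, the symplectic period sheaf therefore corresponds to a shift of the $L$-sheaf of the Shalika subgroup $\GL_n\ltimes\operatorname{Mat}_n$. This is a categorical counterpart of the theory of symplectic periods of Jacquet and Rallis \cite{JR}.
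\end{remark}

\subsection{Relation to earlier work}
The global conjecture is known in the group case \cite{Lin} and has been studied for the Tate and Hecke periods \cite{FW} and the Gross--Prasad period \cite{CW}. To our knowledge the last four rows of \eqref{eq:table} are new. The local conjecture for the three symmetric rows is the subject of \cite{CMNO,CO}; we do not use it.

For $H=G$, Suzuki works in every genus and determines the shift. He uses a theorem of F{\ae}rgeman \cite{Fae} to show that the inverse image of the $L$-sheaf is lisse, and then identifies this lisse sheaf from its constant term. We take from \cite{Suz} the plan of comparing constant terms, and the observation that only the open Bruhat cell contributes on the spectral side. For $H\ne G$ the period sheaf is not lisse. It is also killed by the projection to $\QCoh(\LS_{\check G})$, so its Whittaker coefficients say nothing about it. A different way of recognizing it is needed.

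Gaitsgory, Lafforgue and Raskin \cite{GLR} describe the subquotient of $\IndCoh_\Nilp$ attached to one nilpotent orbit, for local systems with restricted variation, and compute the trace of Frobenius on it. Lemma~\ref{lem:AG} and the weight count in Lemma~\ref{lem:monad} are close to their analysis. To identify an object rather than a trace, one must also control all the other orbits. We do this by a criterion stated in terms of Hecke functors.

\subsection{Outline of the proof}
The main tool is Theorem~\ref{thm:recog}, which holds for every even nilpotent $e\ne0$. It concerns objects $\cF$ with three properties: (A) the Hecke functors lower the cohomological degree of $\cF$ at most at the rate $h$; (B) $\cF$ satisfies a hard Lefschetz theorem at the rate $h$; (C) the tempered part of a constant term of $\cF$ lies in one degree after shearing. The theorem says that such an $\cF$ is determined by a single quasi-coherent sheaf on $\LS_{\check R}$.

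Property (A) excludes the orbits whose neutral element $h'$ satisfies $(h,h')<(h',h')$, and (B) excludes those with $(h,h')<(h,h)$. Only the orbit of $e$ is left. On that orbit the constant term functor is monadic, and (C) removes all higher coherence data.

For $\cP_H$, property (A) comes from Artin's vanishing theorem and (B) from the relative hard Lefschetz theorem. The rate is $h=4\rho_H-2\rho_G$, the function that also governs temperedness of $L^2(G/H)$ in \cite{BK}. Property (C) reduces to the group case.

Section~\ref{s:prelim} collects preliminaries and \S\ref{s:recog} proves the recognition theorem. We check (A) and (B) for both sheaves in \S\ref{s:hecke}, check (C) in \S\ref{s:CT}, and conclude in \S\ref{s:end}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
\begin{itemize}
\item Functors are derived and $\Hom$ denotes a complex. We write $\Psi\colon\IndCoh\to\QCoh$ for the usual projection, and regard $\QCoh$ as a subcategory of $\IndCoh$ through its left adjoint.
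\item We fix $x\in X(k)$. For an affine algebraic group $K$, let $\fLS_K$ be the space of $K$-local systems trivialized at $x$, so that $\LS_K=\fLS_K/K$. A representation of $K$ also denotes the associated vector bundle on $\LS_K$.
\item $V^\mu$ is the irreducible representation of $\check G$ of highest weight $\mu$, and $V^{\mu^*}$ is its dual. The Killing form $(\,,)$ identifies $\cg$ with $\cg^*$.
\item We put $\delta_H=\dim\Bun_H$.
\end{itemize}

\subsection{Singular support operators}\label{ss:ops}
The tangent complex of $\LS_K$ is $C_\dR(X,\fk)[1]$. Its shift by $[-1]$ is the Lie algebra of the inertia group, and so acts on every ind-coherent sheaf. Composing with the Gysin map $\fk[-2]\to C_\dR(X,\fk)$ at $x$, which is surjective on $H^2$, gives operators
\[
\xi\colon\fk\otimes\cF\to\cF[2].
\]
They are the operators that define singular support \cite[Appendix~G]{AG1}. We use the following facts.
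\begin{enumerate}
\item[(a)] They commute with each other and with all morphisms, and are compatible with $!$-pullback and $*$-pushforward.
\item[(b)] They act by zero on the cohomology sheaves of $\Psi\cF$. Indeed, on an affine chart these are $\Ext^*(\cO,\cF)$, and $\Ext^2(\cO,\cO)=0$.
\item[(c)] For coherent $\cF$ and $\cF'$, the sheaf $\Ext^*(\cF,\cF')$ is finitely generated over $\cO\otimes\Sym(\fk)$ \cite[Theorem~4.1.8]{AG1}.
\end{enumerate}

For $K=\check G$ the operators come from an action on $\IndCoh(\LS_{\check G})$ of the symmetric monoidal category $\cS$ of $\check G$-equivariant $\Sym(\cg[-2])$-modules \cite[\S12]{AG1}. We regard $\check G\times\bG_m$-equivariant sheaves on $\cg$ as objects of $\cS$ by placing linear functions in degree $2$. The tautological point $A\in\cg$ acts on each representation $V$, which gives a morphism
\[
A\colon V\otimes\cF\to V\otimes\cF[2].
\]
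For a nilpotent orbit $\bO$, let $\Gamma_\bO\in\cS$ be the local cohomology of $\Sym(\cg)$ along the locally closed subset $\bO$. Each $\cG\in\IndCoh_\Nilp(\LS_{\check G})$ has a finite filtration with subquotients $\Gamma_\bO\,\cG$.

\subsection{Compatibilities of the geometric Langlands equivalence}\label{ss:compat}
\begin{enumerate}
\item[(L1)] Derived Satake \cite{BF} identifies the bounded constructible complexes in the spherical Hecke category at $x$ with the perfect objects of $\cS$, and $\bL_G$ intertwines their actions \cite[Proposition~18.3.8]{GLC2}. We write $T_V$ for the Hecke functor of $V$.
\item[(L2)] Let $P=MN$ be a parabolic. Let $\pp^-,\qq^-$ be the maps from $\Bun_{P^-}$ to $\Bun_G$ and $\Bun_M$, and let $\pp,\qq$ be the maps from $\LS_{\check P}$ to $\LS_{\check G}$ and $\LS_{\check M}$. Put
\[
\CT:=\qq_*\Psi\,\pp^!\colon\IndCoh(\LS_{\check G})\to\QCoh(\LS_{\check M}).
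\]
Then $\CT\circ\bL_G$ is $\Psi\bL_M$ applied to the functor which on the component $\Bun_M^\nu$ equals
\[
\qq^-_!(\pp^-)^*[\langle2\rho_N,\nu\rangle],
\]
up to a constant shift and translation by a fixed $Z(M)^\circ$-bundle. Here $2\rho_N$ is the sum of the roots in $N$. The component $\Bun_M^\nu$ corresponds to the sheaves on which $Z(\check M)$ acts by $-\nu$. This is \cite[Theorem~15.1.13]{GLC3} combined with \cite[Theorem~1.2.3]{DG2}.
\item[(L3)] If $\phi\colon G\to G'$ induces an isogeny of derived groups, then $\bL_G\circ\phi^!\simeq\check\phi_*\circ\bL_{G'}$ \cite[Proposition~2.1.6]{GLC5}.
\item[(L4)] For semisimple $G$, the object $\Psi\bL_{G\times G}(\Delta_!k_{\Bun_G})$ is a shift of the pushforward of $\cO_{\LS_{\check G}}$ along the graph of the Chevalley involution. See \cite{Lin} and \cite[Proposition~2.1]{Suz}.
\item[(L5)] Let $N_M$ be a maximal unipotent subgroup of a reductive group $M$. A $T$-bundle $F_T$ with nonzero maps $\alpha(F_T)\to\omega_X$ for the simple roots $\alpha$ of $M$ defines a function $\chi\colon\Bun_{N_M}^{F_T}\to\bA^1$. The associated Whittaker coefficient is $!$-pullback to this stack, followed by cohomology twisted by $\chi^*\exp$. A holonomic complex whose Whittaker coefficients all vanish is killed by $\Psi\bL_M$ \cite{FR,GLC1}. (The coefficients form holonomic families over powers of $X$, so it is enough to test $k$-points.)
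\end{enumerate}
We also use that for semisimple $\check R$ and $g\ge2$ the stack $\LS_{\check R}$ is classical \cite[Proposition~2.11.2]{BD}. Its dualizing complex is a shift of $\cO$, by Serre duality on $X$.

\subsection{Nilpotent elements}\label{ss:nilp}
Let $e\ne0$ be a nilpotent element, not necessarily even, with orbit $\bO$ and dominant neutral element $h$. Let $\check P=\check M\check N$ be the parabolic with Lie algebra $\cg_{\ge0}$. Recall that
\[
\bO\cap\cg_{\ge2}=\check Pe=\check Me+\cg_{>2},\qquad\bO\simeq\check G\times^{\check P}\check Pe,
\]
and that $\check R$ is the stabilizer of $e$ in $\check M$.

Choose a dominant weight $\lambda$ which is a positive multiple of $h$ under the Killing form. Put $V=V^\lambda$ and $m=\langle\lambda,h\rangle$. The extreme $h$-weight spaces $V_{\pm m}$ are lines, and $\check P$ is the stabilizer of $V_m$. Let $f\in\Sym^m(\cg)$ be the matrix coefficient of $A^m$ from $V_{-m}$ to $V_m$. It has weight $-2\lambda$.

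\begin{lemma}\label{lem:f}
\begin{enumerate}
\item If $A$ is nilpotent with dominant neutral element $h'$ and $(h,h')<(h,h)$, then $A^m=0$ on $V$.
\item If $A\in\cg_{\ge2}$, then $f(A)$ is the only possibly nonzero matrix coefficient of $A^m$, and it depends only on the component of $A$ in $\cg_2$. It is nonzero exactly when $A\in\check Pe$.
\end{enumerate}
\end{lemma}
\begin{proof}
By $\mathfrak{sl}_2$-theory, $A^j\ne0$ on $V$ exactly for $j\le\langle\lambda,h'\rangle$. This gives (1) and $f(e)\ne0$. The first sentence of (2) follows by counting weights. A nonzero $A\in\cg_2$ lies in a graded triple with neutral element $h''\in\cg_0$. Then $h-h''$ centralizes the triple, so it is orthogonal to $h''$. If $h''=h$, then $A\in\check Me$. Otherwise $|h''|<|h|$, and $A^m=0$ by (1).
\end{proof}

\subsection{Subgroups of minimal rank}\label{ss:minrank}
Let $(G,H)$ be in \eqref{eq:table}. Choose maximal tori $T_H\subset T$, and positive roots for both groups by a regular cocharacter of $T_H$. We use the following facts from \cite{Res}. Each $H$-orbit on the flag variety of $G$ contains a $T$-fixed point, and exactly one orbit is closed. Each root of $G$ restricts to a root of $H$, so $H$-dominant coweights are $G$-dominant. Let $\Phi_1$ be the set of roots whose root subgroup lies in $H$. The other roots form pairs $\{\alpha,\theta\alpha\}$ with the same restriction, and the corresponding root space of $H$ projects isomorphically to both $\mathfrak g_\alpha$ and $\mathfrak g_{\theta\alpha}$.

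Let $h$ be the sum of the positive roots in $\Phi_1$. Counting roots gives
\begin{equation}\label{eq:h}
h|_{T_H}=4\rho_H-2\rho_G.
\end{equation}
As a cocharacter of $\check T$, it takes the value $2$ on the simple roots corresponding to $\Phi_1$ and $0$ on the others. It is the neutral element of the nilpotent $e$ in \eqref{eq:table}. Let $P=MN\subset G$ be dual to $\check P$, and put $J=M\cap H$. Then $H\cap P^\pm$ are opposite parabolics of $H$ with Levi $J$.

In the last four rows put $\ell=n,2,2,3$ respectively. There $H$ is the stabilizer of a vector $v$ in a minuscule representation: $\Lambda^2k^{2n}$, $k^{2n}$, the spin representation, or the $27$-dimensional representation. The vector $v$ is a sum of $\ell$ weight vectors whose weights add up to zero, and $\Phi_1$ consists of the roots orthogonal to these weights. The derived group of $M$ is $\SL_\ell\times\SL_\ell$. The $Z(M)^\circ$-invariants in the representation form the space of $\ell\times\ell$ matrices, and $v$ is the identity matrix. In the first row put $\ell=1$. In all cases we get:
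\begin{itemize}
\item $Z(M)^\circ\subset J$, and $M$ acts on $M/J\simeq\SL_\ell$ through a surjection $\kappa\colon M\to M_0:=(\SL_\ell\times\SL_\ell)/\mu_\ell$;
\item $\check R=\PGL_\ell$ maps isomorphically to each factor of $\check M_{\mathrm{ad}}=\PGL_\ell\times\PGL_\ell$.
\end{itemize}
Projection to the first factor thus gives a retraction $\rr\colon\check M\to\check R$ that kills $Z(\check M)$.

\begin{lemma}\label{lem:roots}
Let $B'\supset T$ be any Borel subgroup, and let $P'\supset B'$ be conjugate to $P^-$, with Levi $M'\supset T$. Suppose $H\cap P'$ is not parabolic in $H$. Then some root subgroup of $H$ lies in $B'$ and has a nonzero component along exactly one simple root of $M'$.
\end{lemma}
\begin{proof}
We may assume $H\ne G$. We first show that $M'$ has a root in $\Phi_1$. Suppose not. We claim that the weights of $v$ are trivial on $Z(M')^\circ$. Then $P'$ is defined by a cocharacter of $H$, which is a contradiction.
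\begin{itemize}
\item For $\SL_{2n}$, the form $v$ divides the indices into $n$ pairs, and $M'$ divides them into two blocks of size $n$. No pair lies in one block, which gives the claim.
\item For $\Spin_{2n}$, the weights of $v$ are $\pm\epsilon_i$ and the roots of $M'$ are $\pm\epsilon_a\pm\epsilon_b$. We must have $i\in\{a,b\}$.
\item For $\Spin_7$, take the weights of $v$ to be $\pm\frac12(\epsilon_1+\epsilon_2+\epsilon_3)$. The roots of $M'$ are $\pm\epsilon_c$ and $\pm(\epsilon_a\pm\epsilon_b)$, and the inner sign must be $+$.
\item For $E_6$, write $27=(3,\bar3,1)\oplus(1,3,\bar3)\oplus(\bar3,1,3)$, where the first two copies of $\SL_3$ form the derived group of $M'$. The weights of $v$ either lie in one summand, or there is one in each. Unless they all lie in the first summand, some root of $M'$ is orthogonal to all three.
\end{itemize}

Now let $\beta\in\Phi_1$ be a positive root of $M'$. If $\beta$ is simple, we take its root subgroup. This settles the case $\ell=2$. For $\SL_{2n}$ and $E_6$, the map $\theta$ is induced by an involution of $G$. It is linear, fixes $\Phi_1$, and satisfies $\alpha\perp\theta\alpha$ for $\alpha\notin\Phi_1$. Write $\beta=\sum_{\alpha\in I}\alpha$, where $I$ is an interval of simple roots of $M'$. If the lemma fails, then no $\alpha\in I$ lies in $\Phi_1$, and each $\theta\alpha$ is negative or a simple root of $M'$. Comparing heights in $\beta=\sum\theta\alpha$ shows that $\theta$ permutes $I$. An automorphism of an interval without fixed vertices exchanges two adjacent ones, which contradicts $\alpha\perp\theta\alpha$.
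\end{proof}

\section{A recognition theorem}\label{s:recog}
In this section $\check G$ is adjoint and $e\ne0$ is any even nilpotent element. Thus $\cn=\cg_{\ge2}$.

\subsection{The statement}
The central cocharacter $h$ decomposes $\QCoh(\LS_{\check M})$ by weights, all of which are even. We give a class of weight $w$ and cohomological degree $n$ the \emph{sheared degree} $n+w$. This defines the \emph{sheared t-structure}. We identify its heart with $\QCoh(\LS_{\check M})^\heartsuit$ by shifting each weight component. Let $i\colon\LS_{\check R}\to\LS_{\check M}$ be the natural morphism, which is affine.

\begin{defn}
An object $\cF\in\IndCoh_\Nilp(\LS_{\check G})$ has \emph{type $e$} if the following hold.
\begin{enumerate}
\item[(A)] For each compact $\cK$ there is a constant $c$ such that, for all dominant $\mu$, the complex $\Hom(\cK,V^\mu\otimes\cF)$ lies in degrees $\ge-\langle\mu,h\rangle-c$.
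\item[(B)] For some $\lambda$ as in \S\ref{ss:nilp}, the identity of $\cF$ factors as
\[
\cF\to V\otimes\cF[-m]\xrightarrow{A^m}V\otimes\cF[m]\to\cF.
\]
\item[(C)] $\CT(\cF)$ lies in the sheared heart.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:recog}
To each $\cF$ of type $e$ one can attach a sheaf $\cF^\flat\in\QCoh(\LS_{\check R})^\heartsuit$ such that $\CT(\cF)$ corresponds to $i_*\cF^\flat$. If $\cF_1^\flat\simeq\cF_2^\flat$, then $\cF_1\simeq\cF_2$.
\end{thm}

\subsection{Isolating one orbit}
\begin{prop}\label{prop:isolate}
Suppose $\cF$ satisfies \emph{(A)} and \emph{(B)}. If a morphism $\cG_1\to\cG_2$ in $\IndCoh_\Nilp(\LS_{\check G})$ becomes an isomorphism after applying $\Gamma_\bO$, then $\Hom(\cG_2,\cF)\to\Hom(\cG_1,\cF)$ is an isomorphism.
\end{prop}
\begin{proof}
It suffices to show $\Hom(\Gamma_{\bO'}\cK,\cF)=0$ for compact $\cK$ and $\bO'\ne\bO$. Let $h'$ be the dominant neutral element of $\bO'$. Since $(h-h',h-h')>0$, one of the following two cases occurs.

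\emph{Case 1: $(h,h')<(h,h)$.} Let $I\subset\Sym(\cg)$ be the ideal of $\overline{\bO'}$. Let $Q\in\cS$ be the internal Hom from $\cO(\overline{\bO'})\otimes\cK$ to $\cF$. Then $I$ kills $H^*(Q)$. By Lemma~\ref{lem:f}(1), the matrix coefficients of $A^m$ lie in $I$, so (B) gives $H^*(Q)=I\cdot H^*(Q)=0$. This suffices, because $\Gamma_{\bO'}$ is generated under colimits and shifts by the objects $W\otimes\cO(\overline{\bO'})$, for $W$ a representation of $\check G$.

\emph{Case 2: $(h,h')<(h',h')$.} Localizing the generators just used away from the boundary of $\bO'$, we see that $\Gamma_{\bO'}$ is also generated by the objects $W\otimes R\Gamma(\bO',\cO)$. Use primes for the data of \S\ref{ss:nilp} attached to $\bO'$. By Lemma~\ref{lem:f}(2), $R\Gamma(\bO',\cO)$ is the derived induction from $\check P'$ to $\check G$ of
\[
\cO(\cg'_{\ge2})[1/f']=\colim_n\,\cO(\cg'_{\ge2})\otimes k_{2n\lambda'}[2nm'].
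\]
Resolve $\cO(\cg'_{\ge2})$ by the Koszul complex, filter by characters of a Borel subgroup, and apply the Borel--Weil--Bott theorem. We find $W\otimes R\Gamma(\bO',\cO)=\colim_nC_n$, where $C_n$ is a finite extension of objects
\[
V^\mu\otimes\Sym(\cg[-2])[2nm'+a]
\]
with $|a|$ and $|\mu-2n\lambda'|$ bounded independently of $n$. Note that $\langle\mu^*,h\rangle=\langle\mu,h\rangle$. So by (A), $\Hom(C_n\otimes\cK,\cF)$ lies in degrees $\ge2n\langle\lambda',h'-h\rangle-c'$, with $c'$ independent of $n$. This bound tends to infinity, so the limit over $n$ vanishes.
\end{proof}

\subsection{The constant term monad}
Factor $\pp$ as
\[
\LS_{\check P}\xrightarrow{a}(\LS_{\check P})_\dR\times_{(\LS_{\check G})_\dR}\LS_{\check G}\xrightarrow{b}\LS_{\check G}.
\]
Following \cite{AG2}, let $\cI$ be the category of ind-coherent sheaves on the middle term whose pullback under $a$ is quasi-coherent. Let $b^R$ be the right adjoint of $b_*\colon\cI\to\IndCoh(\LS_{\check G})$, so that $a^!b^R=\Psi\pp^!$. The image of $b_*$ is generated by $\pp_*\QCoh(\LS_{\check P})$ and so has nilpotent singular support.

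\begin{lemma}\label{lem:AG}
For every $\cF$, the counit $b_*b^R\cF\to\cF$ becomes an isomorphism after applying $\Gamma_\bO$.
\end{lemma}
\begin{proof}
The claim is smooth-local on $Y=\LS_{\check G}$. By \cite[\S1]{AG2}, the category $\Dmod(\mathbb P\Sing Y)$ acts on $\IndCoh(Y)/\QCoh(Y)$, compatibly with singular support. Let $Z$ be the projectivized kernel of $\Sing(\pp)$, with its proper map $\varpi\colon Z\to\mathbb P\Sing Y$. By \cite[\S3]{AG2}, the singularity category of $\cI$ is obtained from that of $Y$ by base change along $\varpi$. Hence modulo $\QCoh(Y)$ the counit is the action of $\varpi_*\omega_Z\to\omega$.

The kernel of $\Sing(\pp)$ classifies a $\check P$-local system with a flat section $A$ of $\cn$. A flat section of $\cg$ with values in $\bO$ lies in $\cn$ for exactly one reduction to $\check P$. So $\varpi$ is bijective over the locus $A\in\bO$, and $\varpi_*\omega_Z\to\omega$ is an isomorphism after $!$-restriction to that locus. Since $\Gamma_\bO$ kills $\QCoh(Y)$, the lemma follows.
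\end{proof}

The monad $U=a^!a_*$ on $\QCoh(\LS_{\check P})$ is the enveloping algebra of the relative tangent algebroid $C_\dR(X,\cg/\cp)$. By \cite[Vol.~II, Ch.~9, \S6]{GR} it is a filtered monad with
\[
\gr U\simeq\Sym\big(C_\dR(X,\cg/\cp)\big)\otimes-.
\]
The morphism $\qq$ is the quotient of an affine morphism by the unipotent group $\check N$, so $\qq_*$ is continuous and conservative. By the Barr--Beck theorem, $\qq_*a^!$ identifies $\cI$ with modules over the monad $\mathsf T=\qq_*U\qq^*$. Under this identification $b^R\cF$ is $\CT(\cF)$ with a $\mathsf T$-module structure.

Let $\cH=H^2_\dR(X,\cg_{-2})$, a coherent sheaf of weight $-2$ on $\LS_{\check M}$, and let $\cB=\Sym(\cH)$ be its classical symmetric algebra. By Poincar\'e duality, $\operatorname{Spec}\cB$ classifies an $\check M$-local system with a flat section $A$ of $\cg_2$. We regard $f$ as a function on it by evaluating at $x$. By Lemma~\ref{lem:f}(2), the locus $f\ne0$ is the classical stack underlying $\LS_{\check R}$.

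\begin{lemma}\label{lem:monad}
The monad $\mathsf T$ is right t-exact for the sheared t-structure, and induces $\cB\otimes-$ on the heart. Hence $\mathsf T$-modules in the sheared heart are the same as $\cB$-modules.
\end{lemma}
\begin{proof}
Filter $\check N$ by its $h$-weights. Then each weight component of $\qq_*\cO$ has a finite filtration, with associated graded the same component of $\Sym(C_\dR(X,\cn)^\vee[-1])$. Filter $\cg/\cp$ in the same way and use the projection formula. Up to filtrations that are finite in each weight, $\gr_n\mathsf T$ is tensor product with
\[
\Sym^n\big(C_\dR(X,\cg_{<0})\big)\otimes\Sym\big(C_\dR(X,\cn)^\vee[-1]\big).
\]
The generators of the second factor have degree $\le1$ and weight $\le-2$, hence sheared degree $\le-1$. Those of the first have degree $\le2$ and weight $\le-2$. So they have sheared degree $\le0$, and only $\cH$ contributes in sheared degree $0$.

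Thus $\gr_n\mathsf T$ is right t-exact and induces $\Sym^n(\cH)\otimes-$ on the heart. The latter lowers weights by exactly $2n$, while $\gr_{n'}\mathsf T$ lowers them by at least $2n'$. Therefore the connecting maps into $H^0$ vanish, and the weight grading identifies $H^0(\mathsf T)$ with $H^0(\gr\mathsf T)=\cB\otimes-$ as a monad.
\end{proof}

\begin{lemma}\label{lem:invert}
If $\cF$ satisfies \emph{(B)} and \emph{(C)}, then $f$ acts invertibly on the $\cB$-module $\cM=\CT(\cF)$.
\end{lemma}
\begin{proof}
Put $\cN=\Psi\pp^!\cF$, so that $\cM=\qq_*\cN$. By (a) and (b) of \S\ref{ss:ops}, the operators $\xi$ make the graded sheaf $H^*(\cN)$ a module over $\Sym(\cg/\cp)=\cO(\cn)$. By Lemma~\ref{lem:f}(2), the map $A^m$ on $V\otimes H^*(\cN)$ is divisible by $f$. The other two maps in (B) are $\cO(\cn)$-linear. So $f$ acts invertibly on $H^*(\cN)$.

We now descend this to $\cM$. The functor $\qq_*$ identifies $\QCoh(\LS_{\check P})$ with $\qq_*\cO$-modules. We saw that $\qq_*\cO$ is connective for the sheared t-structure, with $H^0=H^0(\cO)$. So (C) gives $\cN\simeq s_*\cM$, where $s\colon\LS_{\check M}\to\LS_{\check P}$ is the affine section of $\qq$. It follows that the edge map
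\begin{equation}\label{eq:edge}
H^*(\cM)\to R^0\qq_*H^*(\cN)
\end{equation}
is an isomorphism. The subbundle $\cg_{-2}\subset\cg/\cp$ is pulled back from $\LS_{\check M}$, so $\Sym(\cg_{-2})$ acts on the target of \eqref{eq:edge}, with $f$ invertible. It acts on the source through the Gysin map $\cg_{-2}\to\cH$. It remains to compare the two actions.

The inertia of $\LS_{\check G}$, pulled back to $\LS_{\check P}$, is the stabilizer group of the groupoid $\LS_{\check P}\times_{\LS_{\check G}}\LS_{\check P}$. Since the filtration on enveloping algebras is functorial, the action of $\xi$ on $\cN$ factors as
\[
\cg[-2]\otimes\cN\to F_1U(\cN)\to\cN.
\]
The first arrow is natural in $\cN$ and lifts the Gysin map $\cg[-2]\to C_\dR(X,\cg/\cp)$.

Let $\cM_w$ be a weight component of $\cM$; it lies in degree $n=-w$. Consider the map $u\colon F_1U(\qq^*\cM_w)\to\cN$. Its source has top cohomology $H^2_\dR(X,\cg/\cp)\otimes H^n(\qq^*\cM_w)$, in degree $n+2$. By the previous paragraph, $H^{n+2}(u)$ gives the action of $\xi$. By definition, the weight $w-2$ part of $H^{n+2}(\qq_*u)$ is the action of $\cH$. The edge map for the source of $u$ relates the two by the map induced by $\cg_{-2}\subset\cg/\cp$. Naturality of edge maps shows that \eqref{eq:edge} is $\Sym(\cg_{-2})$-linear.
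\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recog}]
By Lemmas~\ref{lem:monad} and~\ref{lem:invert}, $\CT(\cF)$ is a module over $\cB[1/f]$, that is, a sheaf $\cF^\flat$ on $\LS_{\check R}$. If $\cF_1^\flat\simeq\cF_2^\flat$, then the $\mathsf T$-modules $b^R\cF_1$ and $b^R\cF_2$ are isomorphic. So there are an object $\cG=b_*b^R\cF_1$ and maps $u_j\colon\cG\to\cF_j$, which by Lemma~\ref{lem:AG} become isomorphisms after applying $\Gamma_\bO$. By Proposition~\ref{prop:isolate}, each $u_j$ induces a bijection on morphisms into $\cF_1$ and into $\cF_2$. Hence $u_2$ factors uniquely through $u_1$ and $u_1$ factors uniquely through $u_2$, by mutually inverse maps.
\end{proof}

\section{Computation of Hecke functors}\label{s:hecke}
From now on $(G,H)$ and $e$ are as in \eqref{eq:table}.

\subsection{On the automorphic side}
Let $\cX$ be the ind-stack of $G$-bundles with a reduction to $H$ over $X\smallsetminus x$. Since $G/H$ is affine, $\cX$ is a union of closed substacks that are affine and of finite type over $\Bun_G$, and $\Bun_H\subset\cX$ is closed. Let $t\colon\cX\to\Bun_G$ be the projection.

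Let $\cW^\mu$ classify an $H$-bundle together with a modification of type $\mu$ at $x$ of the induced $G$-bundle. Define $\cW^{\le\mu}$ similarly. The natural map $\phi\colon\cW^{\le\mu}\to\cX$ is projective. Its fibers are closed subvarieties of a Schubert variety in $\Gr_G$. Put
\[
\Theta_\mu:=\phi_*\IC_{\cW^{\le\mu}}.
\]
By base change $T_{V^\mu}(\cP_H)[\delta_H]\simeq t_!\Theta_\mu$, up to the harmless convention exchanging $\mu$ and $\mu^*$.

\begin{lemma}\label{lem:amplitude}
$\Theta_\mu$ lies in perverse degrees $[-\langle\mu,h\rangle,\langle\mu,h\rangle]$.
\end{lemma}
\begin{proof}
The stack $\cW^\mu\times_\cX\cW^\mu$ classifies two $H$-bundles identified away from $x$, and a $G$-bundle in position $\mu$ from both. Let $\nu$ be the relative position of the $H$-bundles; it is $G$-dominant. By semismallness of convolution \cite{MV}, the $G$-bundle exists only if $\nu\le\mu+\mu^*$, and it then varies in dimension at most $\langle\rho_G,\mu+\mu^*-\nu\rangle$. So this stratum has dimension at most
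\[
\delta_H+\langle2\rho_H,\nu\rangle+\langle\rho_G,\mu+\mu^*-\nu\rangle=\dim\cW^\mu+\tfrac12\langle\nu,h\rangle\le\dim\cW^\mu+\langle\mu,h\rangle,
\]
by \eqref{eq:h}. Hence the $!$-pushforward of $k_{\cW^\mu}[\dim\cW^\mu]$ lies in perverse degrees $\le\langle\mu,h\rangle$. Applying this to all strata of $\cW^{\le\mu}$ gives the upper bound. The lower bound follows because $\Theta_\mu$ is self-dual.
\end{proof}

\begin{prop}\label{prop:autAB}
$\bL_G(\cP_H)$ satisfies \emph{(A)} and \emph{(B)}.
\end{prop}
\begin{proof}
By Artin's theorem $t_!$ is left t-exact. So $T_{V^\mu}(\cP_H)$ lies in perverse degrees $\ge\delta_H-\langle\mu,h\rangle$. A compact object of $\Dmod(\Bun_G)$ is the $!$-extension of a bounded complex on a quasi-compact open substack \cite{DG1}. With (L1), this gives (A).

For (B), choose $\lambda$ to be a cocharacter of $T_H$. This is possible because the coroots of the roots in $\Phi_1$ lie in $T_H$. Note that $\lambda^*=\lambda$. The fiber of $\phi$ over a point of $\Bun_H$ is the union of the orbits $\Gr_H^\nu$ for which $\nu\le\lambda$ in the dominance order of $G$. On $\Gr_H^\nu$ the sheaf $\IC_\lambda$ lies in degrees $\le-\langle2\rho_G,\nu\rangle$, and by parity in degrees $\le-\langle2\rho_G,\nu\rangle-2$ if $\nu\ne\lambda$. By \eqref{eq:h}, the orbits with $\nu\ne\lambda$ contribute to the cohomology of the fiber only in degrees $\le m-2$. The orbit $\Gr_H^\lambda$ contributes its fundamental class in degree $m$. So the ordinary cohomology sheaf of $\Theta_\lambda|_{\Bun_H}$ in degree $m-\delta_H$ is the constant sheaf.

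By the decomposition theorem \cite{BBD}, ${}^pH^m(\Theta_\lambda)$ is the direct sum of its parts with given strict support, each of which is an intersection complex. (This splitting is canonical, so it descends from smooth charts.) By Lemma~\ref{lem:amplitude}, at the generic point of $\Bun_H$ only the part with support $\Bun_H$ contributes in degree $m-\delta_H$. Since $\Bun_H$ is smooth, this part is $k_{\Bun_H}[\delta_H]$.

Let $c$ be the first Chern class of the determinant line bundle on the local Hecke stack. Up to sign it is relatively ample for $\phi$. By the relative hard Lefschetz theorem \cite{BBD}, the composite
\[
{}^pH^{-m}(\Theta_\lambda)\to\Theta_\lambda[-m]\xrightarrow{c^m}\Theta_\lambda[m]\to{}^pH^m(\Theta_\lambda)
\]
is an isomorphism. So the identity of $k_{\Bun_H}[\delta_H]$ factors through $c^m$. Applying $t_!$, we obtain (B) with $c$ in place of $A$.

Finally, under (L1) the class $c$ gives equivariant maps $W\to W\otimes\cg$, natural in the representation $W$. They form a derivation for the tensor product, because the determinant line bundle is multiplicative. They therefore come from an invariant element of $\cg\otimes\cg$. As $\cg$ is simple and $c\ne0$, the class $c$ is a nonzero multiple of $A$.
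\end{proof}

\subsection{On the spectral side}\label{ss:specAB}
Put $\check S^+=\check S\rtimes\bG_m\subset\check G$. Then $\iota$ factors as
\[
\fLS_{\check S}/\check S^+\xrightarrow{j}\fLS_{\check G}/\check S^+\to\LS_{\check G}.
\]
The map $j$ is a closed embedding. Indeed, a flat reduction is determined by its value at $x$, the variety $\check G/\check P^-$ is proper, and $\check P^-/\check S$ is affine. Since $\psi\ne0$, the map $\Sigma$ is surjective on $H^1$ of tangent complexes, hence quasi-smooth. So $\cE_0:=j_*\Sigma^!k$ is coherent. We have
\[
\cE:=j_*\Sigma^!\exp^\spec=\cE_0[\xi_0^{-1}].
\]
By (a) of \S\ref{ss:ops}, an element $y\in\cn^-$ acts on $\cE_0$ by $\psi(y)\xi_0$.

\begin{lemma}\label{lem:fE}
The polynomial $f$ acts invertibly on $\cE$.
\end{lemma}
\begin{proof}
The common zero locus of the elements of $\ker(\psi|_{\cn^-})$ is $ke+\cg_{\le0}$. For $z\in\cg_{\le0}$ we have $f(\tau e+z)=\tau^mf(e)$, by counting weights. So $f$ acts on $\cE_0$ as $f(e)\xi_0^m$, and $f(e)\ne0$.
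\end{proof}

\begin{prop}\label{prop:specAB}
$\Poinc_e^\spec$ satisfies \emph{(A)} and \emph{(B)}.
\end{prop}
\begin{proof}
The functor $\Gamma_\Nilp$ commutes with the action of $\cS$, and it does not change morphisms out of $\IndCoh_\Nilp$. So we may work with $\iota_*\Sigma^!\exp^\spec$.

For (A), let $\cK$ be coherent. Then
\[
\Hom(\cK,V^\mu\otimes\iota_*\Sigma^!\exp^\spec)=R\Gamma\big(\check S^+,V^\mu\otimes\Hom_{\fLS_{\check G}}(\cK,\cE)\big).
\]
By (c) of \S\ref{ss:ops}, the sheaf $\Ext^*(\cK,\cE_0)$ is finitely generated over $\cO_{\fLS_{\check S}}\otimes\Sym(\cg/\ker(\psi|_{\cn^-}))$. The generators of the second factor have degree $2$ and $h$-weight $\ge-2$. The map $\fLS_{\check S}\to\fLS_{\check R}$ is affine, $h$ acts trivially on its target, and the functions on its fibers have weights $\ge0$. So the sheared degrees of $\Ext^*(\cK,\cE_0)$ are bounded below, say by $-c$.

This bound is preserved by taking global sections. It is preserved by inverting $\xi_0$, which has sheared degree $0$. It is preserved by $\check N^-$-cohomology, since $(\cn^-)^*$ has positive weights. Tensoring with $V^\mu$ lowers it by at most $\langle\mu,h\rangle$. On $\bG_m$-invariants the sheared degree is the cohomological degree, and (A) follows.

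For (B), the line $V_{-m}$ is a subrepresentation and $V_m$ is a quotient of $V|_{\check S^+}$. The group $\check S$ acts trivially on both. The composite
\[
V_{-m}\otimes\cE[-m]\to V\otimes\cE[-m]\xrightarrow{A^m}V\otimes\cE[m]\to V_m\otimes\cE[m]
\]
is $f$, so it is an isomorphism by Lemma~\ref{lem:fE}. Powers of $\xi_0$ identify both ends with $\cE$. Pushing forward to $\LS_{\check G}$ gives (B).
\end{proof}

\section{Computation of constant term functors}\label{s:CT}

\subsection{On the automorphic side}
By base change, $\qq^-_!(\pp^-)^*\cP_H$ is the $!$-pushforward to $\Bun_M$ of the constant sheaf on $\Map(X,H\backslash G/P^-)$. The maps that land in the closed orbit form the closed substack $\Bun_{H\cap P^-}$. Let $\cA$ be the contribution of its open complement. It is a locally bounded holonomic complex, because the map to $\Bun_M$ has finite type and unipotent relative stabilizers.

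\begin{lemma}\label{lem:open}
$\Psi\bL_M(\cA)=0$.
\end{lemma}
\begin{proof}
We first reduce to the Verdier dual $\bD\cA$. By (L1), an object is killed by $\Psi\bL_M$ if and only if it is killed by every perfect object of $\cS$ (for $M$) supported at $0$. A constructible spherical complex $K$ is supported at $0$ if and only if $\bigoplus_\mu\Ext^*(\IC_\mu,K)$ is finite-dimensional. This is also equivalent to $\bigoplus_\mu\Ext^*(K,\IC_\mu)$ being finite-dimensional. So this class of complexes is stable under $\bD$. Since Hecke functors commute with $\bD$, it suffices to show $\Psi\bL_M(\bD\cA)=0$.

Let $B'\subset P^-$ be the preimage of a Borel subgroup of $M$, with unipotent radical $N'$. By (L5) and base change, we must show
\[
C_c(\cY,\chi^*\exp)=0
\]
for each $F_T$ as in (L5). Here $\cY$ classifies a $B'$-bundle lifting $F_T$, with a section $\sigma$ of the associated $G/H$-bundle that generically avoids the closed $P^-$-orbit.

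Stratify $\cY$ by the $B'$-orbit $O\subset G/H$ that contains $\sigma$ generically. A stratum is covered by finitely many open substacks $\cY_y=\{\sigma(y)\in O\}$, where $y\in X$ is not a zero of the maps $\alpha(F_T)\to\omega_X$. After conjugating by the Weyl group, we may assume $O$ is the orbit of the base point $v$, and we are in the situation of Lemma~\ref{lem:roots}. Let $u\colon\bG_a\to N'_v:=N'\cap H$ be the root subgroup given by that lemma, and let $\alpha$ be the corresponding simple root.

Write $T=T_H\times T'$. The $N'$-orbits on $O$ are those of the points $\tau v$ with $\tau\in T'$. Choose a coordinate $z$ at $y$ and trivialize $F_T$ on the formal disc. A point of $\cY_y$ then determines an arc $\tau\in T'[[z]]$. The trivializations of the $B'$-bundle on the disc in which $\sigma=\tau v$ form an $N'_v[[z]]$-torsor over $\cY_y$. The loop group $N'_v((z))$ acts on this torsor, with $\gamma$ regluing the bundle by $\tau\gamma\tau^{-1}$.

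The element $u(s/z)$ changes $\chi$ by $s$ times a nonzero constant multiple of $\alpha(\tau(y))$, which is an invariant unit. Divide the torsor by a subgroup of finite codimension normalized by these elements. We obtain an affine space bundle over $\cY_y$ with a $\bG_a$-action, along whose orbits $\chi$ is a nonconstant linear function. So $C_c(\cY_y,\chi^*\exp)=0$. The same argument applies to intersections of the $\cY_y$, and the lemma follows.
\end{proof}

Let $\cD$ be the $!$-pushforward of the constant sheaf along $\Bun_J\to\Bun_M$. We write $\rr$ also for the induced map $\LS_{\check M}\to\LS_{\check R}$.

\begin{lemma}\label{lem:closed}
After a shift, $\Psi\bL_M(\cD)$ lies in $\QCoh(\LS_{\check M})^\heartsuit$ and $\rr_*\Psi\bL_M(\cD)\simeq\cO_{\LS_{\check R}}$.
\end{lemma}
\begin{proof}
Let $\cD_0$ be the $!$-pushforward of the constant sheaf along $\Bun_{\PGL_\ell}\to\Bun_{M_0}$, and put $\cL=\Psi\bL_{M_0}(\cD_0)$. Let $\upsilon\colon\SL_\ell\times\SL_\ell\to M_0$ be the quotient map. Since $M/J=M_0/\PGL_\ell=\SL_\ell$, base change gives
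\[
\cD\simeq\kappa^*\cD_0,\qquad\upsilon^*\cD_0\simeq\Delta_!k_{\Bun_{\SL_\ell}}.
\]
Both $\kappa$ and $\upsilon$ induce smooth maps on stacks of bundles. By (L3) and (L4), after shifts we have $\Psi\bL_M(\cD)\simeq\check\kappa_*\cL$, and $\check\upsilon_*\cL$ is the pushforward of $\cO_{\LS_{\check R}}$ along a graph in $\LS_{\check R}\times\LS_{\check R}$. Projecting to the first factor gives the second assertion. Moreover $\check\upsilon_*\cL$ lies in the heart, since the graph map is affine and $\LS_{\check R}$ is classical.

The functor $\check\kappa_*$ is t-exact, because $\check M_0\to\check M$ has finite kernel and affine cokernel. So it remains to show that $\cL$ lies in the heart. As $W$ runs through the irreducible representations of $\check M_0$, the functors $\check\upsilon_*(W\otimes-)$ are t-exact and jointly conservative. Write $W=W_1\boxtimes W_2$. The stalk of $\upsilon^*T_W\cD_0$ at $(E_1,E_2)$ is the compactly supported cohomology of the space of isomorphisms $E_1\simeq E_2$ away from $x$, together with a $\PGL_\ell$-lattice at $x$. The coefficients are $\IC_{W_1}\boxtimes\IC_{W_2}$. Pushing forward along the map that forgets the lattice gives a convolution of two Satake sheaves, which is perverse. Hence
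\[
\upsilon^*T_W\cD_0\simeq T_{W'\boxtimes1}(\Delta_!k)
\]
for a representation $W'$ of $\check R$. So $\check\upsilon_*(W\otimes\cL)\simeq W'\otimes\check\upsilon_*\cL$ lies in the heart.
\end{proof}

\begin{prop}\label{prop:autC}
A shift $\cF$ of $\bL_G(\cP_H)$ satisfies \emph{(C)} and $\rr_*\CT(\cF)\simeq\cO_{\LS_{\check R}}$.
\end{prop}
\begin{proof}
By (L2) and Lemma~\ref{lem:open}, only $\Bun_{H\cap P^-}$ contributes. The map $\Bun_{H\cap P^-}\to\Bun_J$ is an iterated torsor under vector bundle stacks. Its relative dimension in degree $\nu$ is $\langle2\rho_{H\cap N},\nu\rangle$ plus a constant. Including the shift in (L2), the contribution on $\Bun_M^\nu$ is, up to a constant shift,
\[
\cD[-\langle4\rho_{H\cap N}-2\rho_N,\nu\rangle]=\cD[-\langle\nu,h\rangle].
\]
The equality is \eqref{eq:h} restricted to $Z(M)^\circ$. The translation in (L2) preserves $\cD$, since $Z(M)^\circ\subset J$. The component $\Bun_M^\nu$ corresponds to the $h$-weight $-\langle\nu,h\rangle$. So Lemma~\ref{lem:closed} shows that $\CT(\bL_G\cP_H)$ lies in a single sheared degree. The functor $\rr_*$ kills all nonzero weights, so it is unaffected by the shearing. The last assertion therefore also follows from Lemma~\ref{lem:closed}.
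\end{proof}

\subsection{On the spectral side}
\begin{prop}\label{prop:specC}
A shift $\cF$ of $\Poinc_e^\spec$ satisfies \emph{(C)} and $\rr_*\CT(\cF)\simeq\cO_{\LS_{\check R}}$.
\end{prop}
\begin{proof}
The left adjoint of $\CT$ lands in $\IndCoh_\Nilp$, so we may omit $\Gamma_\Nilp$. Let
\[
\widetilde\pp\colon\cZ=\LS_{\check P}\times_{\LS_{\check G}}\fLS_{\check G}\to\fLS_{\check G}
\]
be the base change of $\pp$. Then $\CT(\Poinc_e^\spec)$ is the pushforward of $\Psi\widetilde\pp^!\cE$ along $\cZ/\check S^+\to\LS_{\check M}$.

Taking the fiber at $x$ gives a map $\cZ\to\check G/\check P\subset\mathbb P(V)$. Let $L\subset V\otimes\cO_\cZ$ be the tautological line. The open $\check N^-$-orbit is the locus where the projection $\varsigma\colon L\to V_m$ is nonzero. By (a) and (b) of \S\ref{ss:ops}, the tautological parabolic subalgebra acts by zero on $H^*(\Psi\widetilde\pp^!\cE)$. So on this sheaf $A$ lies in the tautological nilradical, and by Lemma~\ref{lem:f}(2) the map $A^m$ factors through $L$. Hence the action of $f$ is divisible by $\varsigma$. By Lemma~\ref{lem:fE}, $\varsigma$ acts invertibly. Thus $\Psi\widetilde\pp^!\cE$ is the pushforward of its restriction to the open locus $\varsigma\ne0$.

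On that locus we apply base change for $j$. A pair of flat reductions that is in the open cell at $x$ is in the open cell everywhere, and $\check P\cap\check S=\check R$. So the relevant open part of $\LS_{\check P}\times_{\LS_{\check G}}(\LS_{\check S}/\bG_m)$ is $\LS_{\check R}\times\mathbb B\bG_m$. Since $\psi$ is trivial on $\check R$, the map $\Sigma$ factors there through the point of $\Omega\bA^1$. The pullback of $\exp^\spec$ is therefore $\omega_{\LS_{\check R}}\otimes k[\xi_0^{\pm1}]$.

The second factor is the regular representation of $\bG_m$, placed in sheared degree $0$. Hence $\CT(\Poinc_e^\spec)$ is $i_*\omega_{\LS_{\check R}}$ with its weight $w$ component shifted by $[w]$. Both assertions follow, because $\omega_{\LS_{\check R}}$ is a shift of a trivial line bundle on a classical stack and $\rr\circ i=\mathrm{id}$.
\end{proof}

\section{Concluding the proof}\label{s:end}
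\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cF_1$ and $\cF_2$ be the shifts of $\bL_G(\cP_H)$ and $\Poinc_e^\spec$ given by Propositions~\ref{prop:autC} and~\ref{prop:specC}. Conditions (A) and (B) are invariant under shifts. So by Propositions~\ref{prop:autAB} and~\ref{prop:specAB}, both objects have type $e$. Since $\rr\circ i=\mathrm{id}$ and $\rr_*$ is unaffected by shearing,
\[
\cF_j^\flat\simeq\rr_*i_*\cF_j^\flat\simeq\rr_*\CT(\cF_j)\simeq\cO_{\LS_{\check R}}\qquad(j=1,2).
\]
Theorem~\ref{thm:recog} now gives $\cF_1\simeq\cF_2$.
\end{proof}

\end{document}
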